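\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\side}{side}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bX}{\mathbb X}
\newcommand{\bE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}

\title{Coarse tangent fields for Carleson families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A75, 30L05, 26B25}
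\keywords{tangent field, Carleson packing, null set, Analyst's Traveling Salesman}

\begin{document}

\begin{abstract}
David, Eriksson-Bique and Schul proved a quantitative form of the Alberti--Cs\"ornyei--Preiss tangent field theorem for porous sets. They asked what holds for general families of balls, in particular for Carleson families, which are the quantitative counterpart of null sets.

We show that a $d$-dimensional Carleson family in any Hilbert space carries a field of $(d-1)$-planes with the following property. Along every curve, Jones's square sum, computed only with lines parallel to the field, is at most $C\log(1/\eta)$ times the length plus $\eta$ times the trivial bound. In $\R^d$ this property characterizes Carleson families, and a version holds in all metric spaces. The estimate is sharp: some planar Carleson family has no coarse tangent field in the original sense, although every disjoint family of discs has one. The same example shows that quantitative differentiation has no converse in the plane.
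\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A square is crossed by curves in all directions. A set of zero area, however complicated, leaves curves essentially one direction at each point.

To make this precise, let $E$ be a subset of a real Hilbert space $\bX$. A \emph{$k$-dimensional pointwise weak tangent field} for $E$ is a Borel choice of subspaces $\tau(x)$, $x\in E$, of dimension at most $k$, such that the tangent line of any rectifiable curve $\Gamma$ lies in $\tau(x)$ for $\cH^1$-a.e.\ $x\in\Gamma\cap E$.

\begin{theorem}[Alberti--Cs\"ornyei--Preiss \cite{ACP}]\label{thm:ACP}
Every Borel null set in $\R^2$ has a $1$-dimensional pointwise weak tangent field.
\end{theorem}

David, Eriksson-Bique and Schul \cite{DES} looked for a quantitative version in the spirit of the Traveling Salesman Theorem \cite{Jones}. They attach planes to balls instead of points, and count the balls in which a curve fails to follow the plane. For the family of all balls of a doubling set $E$, they showed that $(d-1)$-planes suffice exactly when no $d$-dimensional disc lies very close to $E$ relative to its radius \cite[Theorems 1.11 and 1.17]{DES}. In $\R^d$ this says that $E$ is porous, which is far stronger than being null.

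The quantitative counterpart of a null set is a family of balls with a Carleson packing condition. Question 1.22 of \cite{DES} asks about general families, and singles out Carleson families and disjoint discs. We settle both cases.

\subsection{Carleson families}
A \emph{family of balls} in a metric space $M$ is a countable indexed family of closed balls $B=B(x_B,r_B)$. We write $AB=B(x_B,Ar_B)$ and
\[
\cF[s,t]=\{B\in\cF:s\le r_B\le t\}.
\]

\begin{definition}
Let $d\in\mathbb N$. The family $\cF$ is \emph{$d$-Carleson}, with constant $K\ge1$, if
\[
\sum\{r_B^d: B\in\cF,\ r_B\le r,\ \dist(x_B,x)\le r\}\le Kr^d\qquad(x\in M,\ r>0).
\]
\end{definition}

Recall that a \emph{multiresolution family} for a set consists of the balls $B(z,2^{1-k})$, where $z$ runs through nested $2^{-k}$-nets of the set. Such a family is $d$-Carleson if the set has Assouad dimension less than $d$. A general Carleson family has no porosity at all: it may cover a ball completely by arbitrarily small balls.

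\subsection{Coarse tangent fields}
The following notions are from \cite{DES}. A \emph{$k$-dimensional coarse plane field} assigns to each $B\in\cF$ a subspace $\tau(B)\subseteq\bX$ of dimension at most $k$. For a rectifiable curve $\Gamma$, of length $\ell(\Gamma)$, and for $A\ge1$, put
\begin{align*}
\beta^\tau_\Gamma(AB)&=\frac1{\diam AB}\inf_\Lambda\ \sup_{x\in\Gamma\cap AB}\dist(x,\Lambda),\\
\theta^\tau_\Gamma(AB)&=\frac1{\diam AB}\inf_\Lambda\Big(\sup_{x\in\Gamma\cap AB}\dist(x,\Lambda)+\sup_{y\in\Lambda\cap AB}\dist(y,\Gamma)\Big),
\end{align*}
where $\Lambda$ ranges over the affine lines parallel to $\tau(B)$. If all lines are allowed, one gets the usual numbers $\beta_\Gamma$ and $\theta_\Gamma$.

\begin{definition}\label{def:coarse}
The field $\tau$ is a \emph{coarse $\epsilon$-tangent field} with inflation $A$ if there is a $C$ such that every rectifiable curve $\Gamma$ satisfies
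\[
\sum\{\diam B: B\in\cF,\ B\cap\Gamma\ne\emptyset,\ \diam B\le\diam\Gamma,\ \theta^\tau_\Gamma(AB)\ge\epsilon\}\le C\ell(\Gamma).
\]
It is a \emph{coarse tangent field} if this holds for every $\epsilon>0$, with $C$ depending on $\epsilon$.
\end{definition}

\subsection{Main results on coarse tangent fields}
Our main theorem is a traveling salesman inequality in which the planes are chosen before the curve.

\begin{theorem}\label{thm:main}
Let $\cF$ be a $d$-Carleson family in a Hilbert space $\bX$, with $d\ge2$ and constant $K$, and let $A\ge1$. For each $\eta\in(0,\frac12)$ there is a $(d-1)$-dimensional coarse plane field $\tau$ on $\cF$ such that
\begin{equation}\label{eq:main}
\sum_{\substack{B\in\cF[s,t]\\B\cap\Gamma\ne\emptyset}}\beta^\tau_\Gamma(AB)^2\diam B\le C\log\frac1\eta\cdot\ell(\Gamma)+\eta\sum_{B\in\cF[s,t]}\ell(\Gamma\cap3B)
\end{equation}
for all rectifiable curves $\Gamma$ and all $0<s\le t\le\diam\Gamma$. The constant $C$ depends only on $d$, $K$ and $A$.
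\end{theorem}

The last sum is, up to a constant, the trivial bound that holds for every field. For instance, if no point lies in more than $N\ge3$ of the balls $3B$, the trivial bound is $N\ell(\Gamma)$, and the choice $\eta=1/N$ improves it to $C\log N\cdot\ell(\Gamma)$. For a porous planar set, the square sum over all scales may diverge for every field \cite[Theorem 1.19]{DES}. We now see that over $N$ scales it need only grow like $\log N$.

In the top dimension the hypothesis is also necessary.

\begin{theorem}\label{thm:iff}
Let $d\ge2$ and $A\ge1$. There is $\eta_0=\eta_0(d,A)>0$ such that the following are equivalent for any subfamily $\cF$ of a multiresolution family for $\R^d$.
\begin{enumerate}[(i)]
\item $\cF$ is $d$-Carleson.
\item There is a $C$ such that for every $\eta\in(0,\frac12)$ some field of hyperplanes satisfies \eqref{eq:main}.
\item For $\eta=\eta_0$ and some $C$, some field of hyperplanes satisfies \eqref{eq:main} for all line segments $\Gamma$.
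\end{enumerate}
\end{theorem}

In view of Theorem \ref{thm:ACP}, one might expect the term with $\eta$ to be removable, at least in the weak form of Definition \ref{def:coarse}. It is not. Below, $\alpha_f(B)$ denotes the infimum of $\sup_B|f-a|/\diam B$ over affine maps $a$.

\begin{theorem}\label{thm:example}
There is a $2$-Carleson subfamily $\cF$ of a multiresolution family for $\R^2$ with the following properties, for every $A\ge1$ and $\epsilon=1/(12A)$.
\begin{enumerate}[(i)]
\item Suppose that a line field $\tau$ and numbers $C_0,\eta\ge0$ satisfy
\begin{equation}\label{eq:weak}
\sum_{\substack{B\in\cF[s,t],\ B\cap\Gamma\ne\emptyset\\ \beta^\tau_\Gamma(AB)\ge\epsilon}}\diam B\le C_0\ell(\Gamma)+\eta\sum_{B\in\cF[s,t]}\ell(\Gamma\cap3B)
\end{equation}
for all segments $\Gamma$ and all $0<s\le t\le\frac12\diam\Gamma$. Then $\eta\ge c\,16^{-C_0}$, where $c>0$ is absolute. In particular, $\cF$ has no $1$-dimensional coarse $\epsilon$-tangent field, and the logarithm in \eqref{eq:main} is optimal.
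\item Every Lipschitz map $f\colon\R^2\to\R^n$ has $\inf_{B\in\cF}\alpha_f(AB)=0$.
\end{enumerate}
\end{theorem}

By Dorronsoro's theorem \cite{Dorronsoro}, the balls of a multiresolution family on which a Lipschitz map is uniformly far from affine form a Carleson family. Part (ii) says that the converse fails. In contrast, every planar null set does lie in the non-differentiability set of a Lipschitz map \cite{ACP}.

For disjoint discs the answer is different.

\begin{theorem}\label{thm:disjoint}
Every family of discs in $\R^2$ with disjoint interiors has a $1$-dimensional coarse tangent field with any given inflation $A\ge1$.
\end{theorem}

Theorem \ref{thm:main} comes from a statement about arbitrary metric spaces, a setting also raised in \cite{DES}. Directions are measured through a Lipschitz map $\varphi\colon M\to\bX$, as in \cite{Bate}. For a path $\gamma$ in $M$ we write
\[
\Delta([a,b])=\varphi(\gamma(b))-\varphi(\gamma(a)).
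\]

\begin{theorem}\label{thm:metric}
Let $\cF$ be a $d$-Carleson family in a metric space $M$, with constant $K$. Let $\varphi\colon M\to\bX$ be $1$-Lipschitz and $\eta\in(0,\frac12)$. There are subspaces $\tau(B)\subseteq\bX$ of dimension at most $d-1$ with the following property.

Let $\gamma\colon[0,L]\to M$ be $1$-Lipschitz and $0<s\le t$. Take finitely many pairs $(B,J)$, where $B\in\cF[s,t]$ and $J\subseteq\gamma^{-1}(B)$ is a closed interval, such that intervals paired with the same ball do not overlap. Then
\begin{equation}\label{eq:metric}
\sum_{(B,J)}\frac{\dist(\Delta(J),\tau(B))^2}{r_B}\le C(d,K)\log\frac1\eta\cdot L+\eta\sum_{B\in\cF[s,t]}|\gamma^{-1}(2B)|.
\end{equation}
\end{theorem}

\subsection{Pointwise weak tangent fields}
The basic step of our argument also gives a short proof of Theorem \ref{thm:ACP} in every dimension.

\begin{theorem}\label{thm:pointwise}
If $E$ is a Borel subset of a Hilbert space and $\cH^d(E)=0$, then $E$ has a $(d-1)$-dimensional pointwise weak tangent field.
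\end{theorem}

The case $\bX=\R^d$ was asked in \cite{ACP} and announced by Cs\"ornyei and Jones \cite{CJ}. Conditionally on that announcement, the Hilbert space case appears in \cite[Remark 1.7]{DES}. The corresponding statement for a fixed singular measure follows from the work of De Philippis and Rindler \cite{DR}.

\subsection{Related results and open questions}
\subsubsection{Sources of the method}
In his solution of Laczkovich's problem, G\'asp\'ar \cite{Gaspar} showed that a compact set of volume $v$ in $\R^d$ is sent into finitely many hyperplanes by a proximal map that moves points by $O(v^{1/d})$. Our Lemma \ref{lem:collapse} is a variant of that result. We give a different proof, which minimizes the dual Kantorovich functional over potentials with $1$-Lipschitz gradient. Such potentials also appear in \cite{GJ}.

The link between $1$-Lipschitz perturbations and pointwise tangent fields is studied by Bate \cite{Bate} and Tak\'a\v c \cite{Takac}. The tree in Lemma \ref{lem:tree} is modeled on the cores of \cite{Schul}. The averaging over lines in Theorem \ref{thm:iff} follows \cite[Theorem 1.17]{DES}, and Theorem \ref{thm:disjoint} is obtained by localizing the shadow argument of \cite[Section 5]{DES}.

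\subsubsection{What remains open}
Theorem \ref{thm:iff} characterizes the estimate \eqref{eq:main}. We do not have a characterization for Definition \ref{def:coarse}.

\begin{question}
Which Carleson families in $\R^d$ have a $(d-1)$-dimensional coarse tangent field?
\end{question}

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects background and arranges Carleson families into trees. Section \ref{sec:one} constructs the planes for a single generation of balls. Theorem \ref{thm:pointwise} is proved in Section \ref{sec:pointwise} and Theorem \ref{thm:metric} in Section \ref{sec:metric}. Section \ref{sec:coarse} contains the proofs of Theorems \ref{thm:main}, \ref{thm:iff} and \ref{thm:disjoint}, and Section \ref{sec:example} contains the example.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}
We write $|\cdot|$ for both norms and Lebesgue measure, and $N_r(E)$ for the closed $r$-neighborhood of $E$. A \emph{rectifiable curve} is a compact connected set $\Gamma$ with $\ell(\Gamma)=\cH^1(\Gamma)<\infty$. It has a unit speed parametrization $\gamma\colon[0,2\ell(\Gamma)]\to\Gamma$ with $|\gamma^{-1}(S)|=2\ell(\Gamma\cap S)$ for all Borel sets $S$ \cite[Theorem 4.4]{AO}.

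We use one half of the Traveling Salesman Theorem \cite{Jones,Okikiolu,Schul}; see also \cite{BM}. If $\cG$ is a multiresolution family for a rectifiable curve $\Gamma\subseteq\bX$ and $A'$ is sufficiently large, then
\begin{equation}\label{eq:tst}
\sum_{B\in\cG}\beta_\Gamma(A'B)^2\diam B\lesssim_{A'}\ell(\Gamma).
\end{equation}

Let $\varphi$ and $\gamma\colon[0,L]\to M$ be $1$-Lipschitz. \emph{Dyadic intervals} are obtained from $[0,L]$ by repeated bisection. If $I$ has halves $I_\pm$, put
\[
\ex(I)=|\Delta(I_-)|+|\Delta(I_+)|-|\Delta(I)|\ge0 .
\]
By telescoping, $\sum_I\ex(I)\le L$. Suppose that a finite set $Z$ of dyadic points cuts a dyadic interval $I$ into intervals $I_1,\dots,I_N$. Refining a partition can only lengthen the inscribed polygon, so
\begin{equation}\label{eq:excess}
\sum_i|\Delta(I_i)|-|\Delta(I)|\le\sum\{\ex(I'):I'\subseteq I\text{ dyadic},\ Z\cap\operatorname{int}I'\ne\emptyset\}.
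\end{equation}

Finally, let $q(x)=|x|^2/2$ on $\R^d$, and let $u^*(p)=\sup_x(\langle p,x\rangle-u(x))$. For a convex $u\colon\R^d\to\R$, the following are equivalent \cite[Theorem 18.15]{BC}: $q-u$ is convex; $u^*-q$ is convex; $u$ is differentiable and $\xi=\nabla u$ satisfies
\begin{equation}\label{eq:firm}
|\xi(x)-\xi(x')|^2\le\langle\xi(x)-\xi(x'),x-x'\rangle\qquad(x,x'\in\R^d).
\end{equation}
In that case $\xi$ is $1$-Lipschitz.

\subsection{Trees of balls}
Call a family \emph{lacunary} if any two distinct members with $r_{B'}\le r_B$ satisfy either $r_{B'}\le r_B/1000$, or else $r_{B'}>r_B/2$ and $\dist(x_B,x_{B'})>100r_B$. In the first case we write $B'<B$. In the second we say that the balls are on the same \emph{level}. This is an equivalence relation.

A $d$-Carleson family is a union of $C(d,K)$ lacunary families. Indeed, first sort the balls by $\lfloor\log_2r_B\rfloor$ modulo $11$. Then join two balls with equal $\lfloor\log_2r_B\rfloor$ if their centers are too close. This graph has degree at most $400^dK$, and we color it greedily.

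Two balls are \emph{linked} if $\dist(x_B,x_{B'})\le10(r_B+r_{B'})$.

\begin{lemma}\label{lem:tree}
A finite lacunary $d$-Carleson family has a strict partial order $\prec$ with the following properties.
\begin{enumerate}[(i)]
\item If $B\prec P$, then $B<P$ and $B\subseteq\frac32P$.
\item If $B,B'<P$ are linked, then $B\prec P$ if and only if $B'\prec P$.
\item Distinct incomparable balls are disjoint.
\item The ancestors $\{P:B\prec P\}$ of each $B$ are linearly ordered. We write $B^{\uparrow m}$ for the $m$-th smallest, when it exists.
\item With $K'=2^dK$, we have $\sum_{B^{\uparrow m}=P}r_B^d\le K'(1-1/K')^m\,r_P^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{chain} is a finite sequence of balls in which consecutive balls are linked. We claim that the centers of a chain with radii at most $r$ form a set of diameter at most $25r$. Use induction on the number of levels. Suppose that two balls of the highest level are separated in the chain only by lower balls. By induction, their centers are within $21$ times the larger radius, so the balls coincide. Thus only one ball of the highest level occurs, and every center is within $11r$ of its center. This proves the claim.

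Declare $B\prec P$ if there is a chain of balls, all $<P$, from $B$ to a ball $B'$ with $\dist(x_{B'},x_P)\le r_P+10r_{B'}$. The claim gives (i), while (ii) and (iii) are immediate.

If $B\prec P<R$, then a chain of balls $<R$ joins $B$ to $P$. By (ii), $B\prec R$ if and only if $P\prec R$. So $\prec$ is transitive, and ancestors on different levels are comparable. By (i), two ancestors on the same level coincide. This gives (iv).

Let $T_m$ be the sum of $r_B^d$ over the descendants of $P$ of generation at least $m$, where $P$ has generation $0$. By (i) and packing, any ball $B$ together with its descendants contributes at most $K'r_B^d$. Hence $T_0\le K'r_P^d$ and $T_m\le K'(T_m-T_{m+1})$, which gives (v).
\end{proof}

\section{One generation of balls}\label{sec:one}

\subsection{Collapsing a set of small volume}

\begin{lemma}\label{lem:collapse}
Let $y_1,\dots,y_n\in\R^d$ and $R_1,\dots,R_n>0$, and put $\rho=2d(\sum R_i^d)^{1/d}$. There are unit vectors $e_i$ and a map $\xi\colon\R^d\to B(0,\rho)$ satisfying \eqref{eq:firm} such that, for all $i$ and all $x,x'\in\R^d$,
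\begin{equation}\label{eq:normal}
|\langle e_i,x-x'\rangle|\le|\xi(x)-\xi(x')|+\frac{|x-y_i|^2+|x'-y_i|^2}{4R_i}.
\end{equation}
\end{lemma}

\begin{proof}
Let $U=\bigcup B(y_i,dR_i)$ and $V=B(0,\rho)$, so that $|U|<|V|$. Let $\mathcal C$ be the set of convex $\rho$-Lipschitz functions $u$ for which $q-u$ is convex. On $\mathcal C$ consider
\[
\Phi(u)=\frac1{|U|}\int_Uu+\frac1{|V|}\int_Vu^*.
\]
Adding a constant to $u$ does not change $\Phi$, so we may assume $u(0)=0$, and then $u^*\ge0$. The value is finite for $u(x)=\sup_{p\in V}(\langle p,x\rangle-q(p))$. By the Arzel\`a--Ascoli theorem and Fatou's lemma, there is a minimizer $u$. Put $w=q-u$.

\begin{claim}\label{claim:cap}
There is no affine function $a$ with $\emptyset\ne\{w<a\}\subseteq U$.
\end{claim}

Suppose there is. Then $h=(a-w)_+$ is continuous, nonzero and supported in $U$. The function $\tilde u=u-h=\min(u,q-a)$ has $\tilde u^*=\max(u^*,(q-a)^*)$, so $\tilde u^*-q$ is convex. Therefore
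\[
\hat u(x)=\sup_{p\in V}\big(\langle p,x\rangle-\tilde u^*(p)\big)
\]
belongs to $\mathcal C$. It satisfies $\hat u\le\tilde u$, and $\hat u^*=\tilde u^*$ on $V$.

Let $\lambda>0$, and let $p\in V$ satisfy $\tilde u^*(p)>u^*(p)+\lambda$. The supremum defining $\tilde u^*(p)$ is then attained at a point $x$ of the compact set $\{h\ge\lambda\}$. At this point
\[
\tilde u(x)=\langle p,x\rangle-\tilde u^*(p)\le\hat u(x)\le\tilde u(x),
\]
so $p=\nabla\hat u(x)$. Since $\nabla\hat u$ is $1$-Lipschitz, the set of such $p$ has measure at most $|\{h\ge\lambda\}|$. Integrating in $\lambda$ gives $\int_V(\hat u^*-u^*)\le\int h$. Hence
\[
\Phi(\hat u)-\Phi(u)\le\Big(\frac1{|V|}-\frac1{|U|}\Big)\int h<0 .
\]
This contradiction proves the claim.

Fix $i$ and write $y=y_i$, $R=R_i$, $S=\partial B(y,dR)$. Let $a_0$ be the affine function tangent to $w$ at $y$, and let $Z$ be the closed convex set $\{w=a_0\}$. We check that $y$ lies in the convex hull of $Z\cap S$. Otherwise some affine function $b$ is positive at $y$ and negative on $Z\cap S$. For small $\lambda>0$, the convex set $\{w<a_0+\lambda b\}$ then contains $y$ and misses $S$, contrary to Claim \ref{claim:cap}.

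By Carath\'eodory's theorem, $y$ is a convex combination of points of $Z\cap S$ in which some point $y+dRe$ has weight at least $1/(d+1)$. It follows that $y\pm Re\in Z$. Put $e_i=e$, $\xi=\nabla u$ and $\pi=\nabla w=\mathrm{id}-\xi$. Since $\pi$ is constant on $Z$, we have $\xi(y\pm Re)=\xi(y)\pm Re$.

Given $x$, let $p=\xi(x)-\xi(y)$ and $p'=\pi(x)-\pi(y)$. For the points $x$ and $y\pm Re$, inequality \eqref{eq:firm} reads $\langle p\mp Re,p'\rangle\ge0$. Thus
\[
R|\langle e,\pi(x)-\pi(y)\rangle|\le\langle p,p'\rangle\le\tfrac14|p+p'|^2=\tfrac14|x-y|^2 .
\]
Applying this to both $x$ and $x'$ gives \eqref{eq:normal}.
\end{proof}

\subsection{Construction of the planes}
We transfer the lemma to Hilbert space by a random projection.

\begin{proposition}\label{prop:one}
Let $\cG$ be a finite family of balls in $M$, let $\varphi\colon M\to\bX$ be $1$-Lipschitz, and let $\eta>0$. Put $\sigma=(\sum_{B\in\cG}r_B^d)^{1/d}$. There are subspaces $\tau(B)$ of dimension at most $d-1$ with the following property.

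Let $\gamma\colon I\to M$ be a path, and cut $I$ into consecutive intervals $I_1,\dots,I_N$. Suppose that $\gamma(I_i)\subseteq B_i\in\cG$ for all $i$ in some set $S$. Then
\[
\sum_{i\in S}\frac{\dist(\Delta(I_i),\tau(B_i))^2}{r_{B_i}}\lesssim_d\Big(\sum_{i=1}^N|\Delta(I_i)|-|\Delta(I)|\Big)+\frac\sigma\eta+\eta^2\sum_{i\in S}r_{B_i}.
\]
\end{proposition}

\begin{proof}
Choose an orthonormal basis $(b_\alpha)$ of $\bX$ such that all the points $\varphi(x_B)$ lie in the span of finitely many basis vectors. Let $\omega_\alpha$ be independent and uniform in $\{-1,1\}^d$, and put $Gv=\sum_\alpha\langle v,b_\alpha\rangle\omega_\alpha$. For each $v$ this is defined almost surely, and $\bE|Gv|^2=d|v|^2$. Khintchine's inequality gives $\bE|Gv|^k\lesssim_{d,k}|v|^k$.

Apply Lemma \ref{lem:collapse} with $y_B=G\varphi(x_B)$ and $R_B=r_B/\eta$. We obtain a random map $\xi$ with $|\xi|\le\rho=2d\sigma/\eta$, and random unit vectors $e_B$. They depend on only finitely many signs. Define bounded quadratic forms on $\bX$ by
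\[
Q_B(v)=\bE\langle e_B,Gv\rangle^2 .
\]

Let $v_1,\dots,v_d$ be orthonormal. Let $H$ be the matrix with columns $Gv_j$, and let $\mu$ be its least singular value. The rows of $H$ are independent and have identity covariance, so $\bE(\det H)^2=d!$. Since $(\det H)^2\le\mu\|H\|^{2d-1}$, the Cauchy--Schwarz inequality gives $\bE\mu^2\ge c_d>0$. Hence
\[
\sum_jQ_B(v_j)=\bE|H^Te_B|^2\ge c_d .
\]
Let $\tau(B)$ be the spectral subspace of $Q_B$ for the interval $[0,c_d/2d]$. Then $\dim\tau(B)\le d-1$ and $\dist(v,\tau(B))^2\lesssim_dQ_B(v)$.

Now consider the path. Let $z_i$ be the increment of $\xi\circ G\circ\varphi\circ\gamma$ over $I_i$, and let $a_i=|\Delta(I_i)|$. For $i\in S$, square \eqref{eq:normal} and take expectations. This gives
\begin{equation}\label{eq:local}
\dist(\Delta(I_i),\tau(B_i))^2\lesssim_d\bE|z_i|^2+\eta^2r_{B_i}^2 .
\end{equation}

Indices with $a_i=0$ have $z_i=0$ and may be ignored. Put $v_i=\Delta(I_i)/a_i$, and let $v$ be a unit vector with $\langle v,\Delta(I)\rangle=|\Delta(I)|$. By \eqref{eq:firm},
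\[
\frac{|z_i|^2}{a_i}\le\langle z_i,Gv_i\rangle\le\langle z_i,Gv\rangle+\frac{|z_i|^2}{2a_i}+\frac{a_i}2|G(v_i-v)|^2 .
\]
The sum of the $z_i$ telescopes, and so has norm at most $2\rho$. Therefore
\[
\sum_i\frac{\bE|z_i|^2}{a_i}\le4\sqrt d\,\rho+d\sum_ia_i|v_i-v|^2=4\sqrt d\,\rho+2d\Big(\sum_ia_i-|\Delta(I)|\Big).
\]
Since $a_i\le2r_{B_i}$ for $i\in S$, this and \eqref{eq:local} prove the proposition.
\end{proof}

\section{Proof of the ``pointwise'' Theorem \ref{thm:pointwise}}\label{sec:pointwise}

Take $M=\bX$ and $\varphi=\mathrm{id}$. Choose a sequence of balls, with nonincreasing radii and $\sum r_B^d<\infty$, that covers each point of $E$ infinitely often. Split it into consecutive nonempty finite batches $\cG_1,\cG_2,\dots$, and let $s_j$ be the least radius in $\cG_j$. By making $\cG_{j-1}$ long enough, we arrange that
\[
\Big(\sum_{B\in\cG_j}r_B^d\Big)^{1/d}\le4^{-j}s_{j-2}\qquad(j\ge3).
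\]
Apply Proposition \ref{prop:one} to $\{2B:B\in\cG_j\}$ with $\eta=2^{-j}$, and call the resulting subspaces $\tau(B)$.

Let $B_j(x)$ be the first ball of $\cG_j$ that contains $x$, if there is one. For $x\in E$ define
\[
p_x(v)=\limsup_j\dist(v,\tau(B_j(x))),\qquad\tau(x)=\{v:p_x(v)=0\},
\]
where $j$ runs over the infinitely many indices for which $B_j(x)$ exists. Since $p_x$ is a seminorm, $\tau(x)$ is a subspace. Any orthonormal $v_1,\dots,v_d$ satisfy $\sum_i\dist(v_i,\tau(B))^2\ge1$, so $\dim\tau(x)\le d-1$. If $D$ is a countable dense subset of the closed span of all the $\tau(B)$, weak compactness gives
\[
\dist(v,\tau(x))=\sup_{k\in\mathbb N}\ \inf_{v'\in D}\big(|v-v'|+kp_x(v')\big).
\]
Hence $\tau$ is Borel.

Let $\gamma\colon[0,L]\to\bX$ have unit speed. Fix $\epsilon>0$, and take $j$ so large that $s_{j-2}\le L$. If $B=B_j(\gamma(t))$ exists, let $J_j(t)$ be a dyadic interval containing $t$ with length in $(r_B/2,r_B]$. Then $\gamma(J_j(t))\subseteq2B$. Let $Z_j$ be the set of those $t$ for which
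\[
\dist\big(\Delta(J_j(t)),\tau(B)\big)>\epsilon|J_j(t)| .
\]

The maximal intervals among the $J_j(t)$, $t\in Z_j$, cover $Z_j$ and do not overlap. Use their endpoints to cut the dyadic intervals with length in $(s_{j-2}/2,s_{j-2}]$, and apply Proposition \ref{prop:one} in each of the latter. With \eqref{eq:excess}, we obtain
\[
\epsilon^2|Z_j|\lesssim_d\sum_{s_j<|I|\le s_{j-2}}\ex(I)+2^{-j}L .
\]
The right side is summable in $j$, so almost every $t$ lies in only finitely many $Z_j$. At points of differentiability, $\Delta(J_j(t))/|J_j(t)|\to\gamma'(t)$. Thus $p_{\gamma(t)}(\gamma'(t))\le\epsilon$ for almost every $t\in\gamma^{-1}(E)$. Letting $\epsilon\to0$ completes the proof. \qed

\section{Coarse plane fields in metric spaces}\label{sec:metric}

We now prove Theorem \ref{thm:metric}. The plan is to apply Proposition \ref{prop:one} to the $m$-th generation below each ball, where $m\approx\log(1/\eta)$. That generation has very small volume, which accounts for the factor $\eta$. Each excess $\ex(I)$ is used about $m$ times, which accounts for the logarithm. Implied constants depend only on $d$ and $K$.

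\subsection{Construction of the coarse plane field}
It is enough to treat finite families. Indeed, exhaust $\cF$ by finite families, with fields $\tau_k$. Let $T_B$ be the weak operator limit, along a fixed free ultrafilter, of the orthogonal projections onto $\tau_k(B)$. Then $0\le T_B\le1$. All $d\times d$ determinants $\det\langle T_Bv_i,v'_j\rangle$ vanish, so the range $\tau(B)$ of $T_B$ has dimension at most $d-1$. Moreover,
\[
\dist(v,\tau(B))^2\le|v|^2-\langle T_Bv,v\rangle=\lim_k\dist(v,\tau_k(B))^2,
\]
so \eqref{eq:metric} passes to the limit.

By Section \ref{sec:prelim} we may also assume that $\cF$ is lacunary. Finally, a constant in front of $\eta$ in \eqref{eq:metric} is harmless, since we can replace $\eta$ by $\eta/C$.

By Lemma \ref{lem:tree}(v), there is an integer $1\le m\lesssim\log(1/\eta)$ such that the families $\cG_P=\{B:B^{\uparrow m}=P\}$ satisfy
\begin{equation}\label{eq:small}
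\Big(\sum_{B\in\cG_P}r_B^d\Big)^{1/d}\le\frac{\eta^2r_P}8 .
\end{equation}
Define $\tau$ on each $\cG_P$ by Proposition \ref{prop:one}, with the given $\eta$. If $B$ has no $m$-th ancestor, put $\tau(B)=\{0\}$.

\subsection{Proof of Theorem \ref{thm:metric}}
Fix $\gamma$, $s$, $t$ and the pairs $(B,J)$, and write
\[
W=\sum_{B\in\cF[s,t]}|\gamma^{-1}(2B)| .
\]
Note that $\sum_{(B,J)}|J|\le W$ and $|\Delta(J)|\le\min(|J|,2r_B)$. We first discard three kinds of pairs.

\emph{Large balls.} A ball with $r_B>L$ contributes at most $L^2/r_B$ in total, and at most one such ball on each level meets the path. Together they contribute $\lesssim L$. So we may assume $t\le L$.

\emph{Balls with no $m$-th ancestor in $\cF[s,t]$.} By Lemma \ref{lem:tree}(iii), each point of $M$ lies in at most $m$ of these. A pair contributes at most $2|J|$, so the total is at most $2mL$.

\emph{Very long or very short intervals.} If $|J|>r_B/\eta$ or $|J|<\eta r_B$, the pair contributes at most $4\eta|J|$. The total is at most $4\eta W$.

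Consider a remaining pair, and let $P=B^{\uparrow m}$. Shrink $J$ to the union of the dyadic intervals with length in $(\eta r_B/8,\eta r_B/4]$ that it contains. This changes $\Delta(J)$ by at most $\eta r_B/2$, and $\eta^2r_B\le\eta|J|$, so the total cost is $\lesssim\eta W$.

Call the dyadic intervals with length in $(r_P/8,r_P/4]$ the \emph{top intervals} of $P$. By \eqref{eq:small}, $|J|\le r_P/8$. So after cutting $J$ at most once, we may assume that it lies in a top interval. These changes affect the estimate only by constant factors. Every $J$ is now a nonempty union of dyadic intervals longer than $\eta r_B/8$. In particular $\eta^2r_B\le8\eta|J|$.

Fix $P\in\cF[s,t]$. The balls of $\cG_P$ are disjoint, so the intervals paired with them do not overlap. Let $I$ be a top interval of $P$ containing at least one of them. Then $\gamma(I)\subseteq2P$ by Lemma \ref{lem:tree}(i). Apply Proposition \ref{prop:one} to $I$, cut at the endpoints of these intervals. By \eqref{eq:small}, the term $\sigma/\eta$ is at most $\eta|I|$.

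Let $\cD_P$ be the set of dyadic intervals of length at most $r_P/4$ whose interior contains an endpoint of an interval paired with a ball of $\cG_P$. Summing over $I$ and $P$, and using \eqref{eq:excess}, we obtain
\begin{equation}\label{eq:summed}
\sum_{(B,J)}\frac{\dist(\Delta(J),\tau(B))^2}{r_B}\lesssim\sum_P\sum_{I'\in\cD_P}\ex(I')+\eta W .
\end{equation}

\begin{claim}
Each dyadic interval $I'$ belongs to $\cD_P$ for $\lesssim\log(1/\eta)$ balls $P$.
\end{claim}

\begin{proof}
For each such $P$ there is a ball $B_P\in\cG_P$ that meets $\gamma(I')$, with
\[
\eta r_{B_P}/8<|I'|\le r_P/4 .
\]
In particular $\gamma(I')\subseteq2P$. Note that $B_P$ determines $P$.

The balls $B_P$ with $r_{B_P}\ge|I'|$ lie on $\lesssim\log(1/\eta)$ levels. By lacunarity, each level contains at most one of them.

Among the other $P$, choose one on the lowest level and call it $P_0$. Let $P\ne P_0$ be another. Since $2P$ meets $2P_0$, we have $P_0<P$. The ball $B_P$ meets $2P_0$ and has radius less than $|I'|\le r_{P_0}/4$. So $B_P<P_0$, and these two balls are linked. By Lemma \ref{lem:tree}(ii), they have the same ancestors on all levels above that of $P_0$. Hence $P=B_P^{\uparrow m}$ is one of the first $m$ ancestors of $P_0$.
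\end{proof}

Since $\sum\ex(I')\le L$, the claim and \eqref{eq:summed} prove the theorem. \qed

\section{Proofs of the ``coarse'' Theorems \ref{thm:main}, \ref{thm:iff}, \ref{thm:disjoint}}\label{sec:coarse}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:metric} to the $d$-Carleson family $\{\frac32B:B\in\cF\}$, with $\varphi=\mathrm{id}$. Enlarge any zero subspace to a line. Let $\gamma$ parametrize $\Gamma$ as in Section \ref{sec:prelim}.

Suppose that $B\in\cF[s,t]$ contains a point $x\in\Gamma$. Since $r_B\le\diam\Gamma$, we can follow $\gamma$ from $x$, forward or backward, until it first reaches a point $y$ with $|y-x|=r_B/2$. This gives an interval $J_B$ with $\gamma(J_B)\subseteq\frac32B$.

Every point of $\Gamma\cap AB$ lies within $C_A\beta_\Gamma(2AB)r_B$ of the line through $x$ and $y$. Replacing the direction $y-x$ by its projection onto $\tau(B)$, we get
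\[
\beta^\tau_\Gamma(AB)^2\diam B\lesssim_A\beta_\Gamma(2AB)^2\diam B+\frac{\dist(\Delta(J_B),\tau(B))^2}{r_B}.
\]
Each such $2AB$ lies in a fixed dilate of a ball of comparable size from a multiresolution family for $\Gamma$. By packing, no ball of that family is used more than boundedly often. So \eqref{eq:tst} controls the sum of the first terms, and \eqref{eq:metric} controls the sum of the second terms. Starting with $\eta/C_A$ in place of $\eta$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
Only (iii)$\Rightarrow$(i) remains. Fix $0<s\le T$ and put
\[
\Sigma(x,r)=\sum\{r_B^d:B\in\cF[s,r],\ |x_B-x|\le r\},\qquad K_*=\sup_{x,\ s\le r\le T}r^{-d}\Sigma(x,r).
\]
Only finitely many scales occur, so $K_*<\infty$.

Given $x$ and $r$, choose a unit vector $v$ uniformly, and then choose $z$ uniformly in $v^\perp\cap B(0,2r)$. Apply \eqref{eq:main} to $\Gamma=x+z+[-2r,2r]v$, with $t=r$.

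Let $B$ be counted in $\Sigma(x,r)$. With probability $\gtrsim_d(r_B/r)^{d-1}$, we have $\dist(v,\tau(B))\ge\frac12$ and $\Gamma$ meets $\frac12B$. In that case $\beta^\tau_\Gamma(AB)\gtrsim1/A$. On the other side, every $B\in\cF[s,r]$ has $\bE\,\ell(\Gamma\cap3B)\lesssim_dr_B^d/r^{d-1}$, and this expectation vanishes unless $|x_B-x|\le6r$. Covering $B(x,6r)$ by balls of radius $r$ and taking expectations, we find
\[
r^{-d}\Sigma(x,r)\lesssim_{d,A}C\log(1/\eta_0)+\eta_0K_* .
\]
If $\eta_0$ is small, this bounds $K_*$ independently of $s$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disjoint}]
Let $E$ be the complement of the union of the open discs $\operatorname{int}\frac12B$. We use the coronization \cite[Proposition 4.4]{DES}, which states the following for any $\lambda>1$ and $\delta'>0$. Consider the Christ cubes $Q$ of $E$ whose balls $B(Q)$ meet $\Gamma$ and have diameter at most $\diam\Gamma$. They can be partitioned into exceptional cubes and stopping time regions, so that the exceptional cubes and the top cubes have $\sum\diam B(Q)\lesssim\ell(\Gamma)$. For each cube of a region, $\Gamma\cap\lambda B(Q)$ lies within $\delta'\diam\lambda B(Q)$ of $E$. Moreover $\theta_\Gamma(\lambda B(Q))<\delta'$, and the best line is within angle $\delta'$ of that of the top cube.

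Since $\partial B\subseteq E$, each disc $B$ lies in some $B(Q)$ of comparable size. By disjointness, this assignment is bounded-to-one. Passing to ancestors within a region, we get the following for any $\delta>0$.

Apart from a set of total radius $\lesssim_{\delta,A}\ell(\Gamma)$, the discs that meet $\Gamma$ and have $\diam B\le\diam\Gamma$ fall into classes $\cS$. Each class lies in a ball of some radius $r_\cS$ and has a direction $v_\cS$, and $\sum r_\cS\lesssim_{\delta,A}\ell(\Gamma)$. For $B\in\cS$ and $r_B\le r\le2r_\cS$, some line $\Lambda$ parallel to $v_\cS$ satisfies
\begin{equation}\label{eq:corona}
\Gamma\cap B(x_B,4Ar)\subseteq N_{\delta r}(\Lambda),\qquad\Lambda\cap B(x_B,4Ar)\subseteq N_{\delta r}(\Gamma)\cap N_{\delta r}(E).
\end{equation}

Fix $\epsilon\in(0,\frac12]$, and put $\kappa=\epsilon/100$ and $\delta=\kappa/10$. Fix a finite $\delta$-dense set of unit vectors. For $u$ in this set, let $T(B,u)$ be the supremum of those $T$ for which
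\[
x_B+[-r,r]u\subseteq N_{\kappa r}(E)\quad\text{whenever }4r_B/\kappa\le r\le T .
\]
Let $u_\epsilon(B)$ maximize $T(B,u)$. This choice does not depend on $\Gamma$. If $B\in\cS$, then \eqref{eq:corona} shows that the vector nearest to $v_\cS$ has $T\ge r_\cS$. Hence $T(B,u_\epsilon(B))\ge r_\cS$.

We claim that the discs of $\cS$ for which the line $\R u_\epsilon(B)$ makes an angle at least $\epsilon$ with $\R v_\cS$ have total radius $\lesssim_\epsilon r_\cS$. We may fix the value $u=u_\epsilon(B)$. By disjointness, we may also restrict to $r_B\le\epsilon r_\cS/9$. Let $\pi$ be the orthogonal projection onto $u^\perp$.

Suppose that two such discs, with $r_{B'}\le r_B$, have $\pi(\frac18B)\cap\pi(\frac18B')\ne\emptyset$. With $D=|x_B-x_{B'}|$, the case $r=D$ of \eqref{eq:corona} gives
\[
\tfrac14r_B\ge|\pi(x_B-x_{B'})|\ge\tfrac12\epsilon D-4r_B-4\delta D .
\]
So $D\le r:=9r_B/\epsilon\le r_\cS$. The segment $x_{B'}+[-r,r]u$ therefore meets $\frac14B$, whose distance from $E$ exceeds $\kappa r$. Since $T(B',u)\ge r_\cS$, we must have $r<4r_{B'}/\kappa$, and so $r_{B'}>r_B/50$. By disjointness, the intervals $\pi(\frac18B)$ have overlap $\lesssim_\epsilon1$. This proves the claim.

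It remains to remove the dependence on $\epsilon$, which we do as in \cite[Theorem 7.1]{DES}. Let $\tau_j(B)=\R u_{2^{-j}}(B)$ for $j\ge1$. Let $\tau(B)=\tau_j(B)$ for the first $j$ with $\angle(\tau_j(B),\tau_{j+1}(B))>3\cdot2^{-j}$. If there is no such $j$, let $\tau(B)=\lim\tau_j(B)$.

Fix $k$ and $\Gamma$. After discarding discs of total radius $\lesssim_{k,A}\ell(\Gamma)$, each $\tau_j(B)$ with $j\le k$ is within angle $2^{-j}$ of a line $\Lambda_j$ that satisfies \eqref{eq:corona} with $r=r_B$ and $\delta=2^{-j}/1000$. So $\tau_j(B)$ is within $2^{1-j}$ of a fixed chord of $\Gamma\cap2B$ of length $r_B$. Hence the selection does not stop before $k$, and $\angle(\tau(B),\Lambda_k)\le7\cdot2^{-k}$. By \eqref{eq:corona}, $\theta^\tau_\Gamma(AB)\lesssim2^{-k}$.
\end{proof}

\section{Counterexample: proof of Theorem \ref{thm:example}}\label{sec:example}

The example consists of columns of small squares along short vertical segments, repeated over infinitely many generations. A vertical segment forces most lines in its column to be steep. A suitable horizontal line meets only a small part of each column, but it does so in every generation.

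\subsection{The family}
Fix $k\ge3$ and put $b=2^{k+1}$. For $i\ge0$, let $\cS_i$ consist of the dyadic squares of side $b^{-i}$ in $[0,1]^2$ for which the first $i$ base-$b$ digits of the height of the lower edge are even. They have total area $2^{-i}$. For $S\in\cS_i$ and $2\le j\le k$, let $\cT_j(S)$ consist of the $2^j$ dyadic squares of side $2^{-j}b^{-i}$ in $S$ along its left edge. We say that these squares have \emph{generation} $i$.

To each such square $Q$ attach the ball $B_Q$ of radius $2\side(Q)$ centered at its lower left corner. Let $\cF_k$ be the family of these balls. The balls of generation $i$ are exactly those in $\cF_k[b^{-i-1},\frac12b^{-i}]$. Let $\cF$ be the union of the translates $\cF_k+(100k,0)$. It is part of the multiresolution family given by the nets $2^{-n}\mathbb Z^2$.

Let $R\subseteq[0,1]^2$ be a dyadic square with $b^{-i-1}<\side(R)\le b^{-i}$. It contains no square of generation less than $i$. Its squares of generation $i$ have total area at most $2|R|$. Those of generation $i'>i$ have total area at most $2^{i+1-i'}|R|$. Hence $\sum_{Q\subseteq R}|Q|\le4|R|$ for every $k$, and $\cF$ is $2$-Carleson.

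Let $\nu$ be the law of a number $y\in[0,1]$ whose base-$b$ digits are independent and uniform among the even digits. The vertical side of a square $Q$ of generation $i$ has $\nu$-measure $2^i\side(Q)$.

\subsection{Proof of (i)}
We may assume that $\eta$ is below a small absolute constant. Take $k=\lceil4C_0\rceil+8$ and work with the copy of $\cF_k$.

Call $Q$ \emph{steep} if $\tau(B_Q)$ makes an angle at least $\pi/4$ with the horizontal. If a horizontal segment crosses a steep square $Q$, then $\beta^\tau_\Gamma(AB_Q)\ge1/(12A)$. The same holds if a vertical segment contains the left edge of a square that is not steep. Let $p_{ij}$ be the proportion of steep squares in $\bigcup_{S\in\cS_i}\cT_j(S)$.

First apply \eqref{eq:weak} to the left edge $\Gamma$ of $S\in\cS_i$, with $[s,t]=[b^{-i-1},\frac12b^{-i}]$. Fewer than $k$ scales occur, so the last sum is $\lesssim k\ell(\Gamma)$. Averaging over $S$ gives
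\[
\sum_{j=2}^k(1-p_{ij})\le C_0+C\eta k\le\frac{3k}8<\frac{k-1}2 .
\]
So for every $i$ there is a $j$ with $p_{ij}\ge\frac12$.

Next apply \eqref{eq:weak} to $\Gamma=[0,1]\times\{y\}$, with $[s,t]=[b^{-N},\frac12]$. For fixed $i$ and $j$, the balls $3B_Q$ have bounded overlap and lie within $6\cdot2^{-j}b^{-i}$ of the lines $x\in b^{-i}\mathbb Z$. They contribute $\lesssim2^{-j}$ to the last sum, which is therefore $\lesssim N$. Integrating in $y$ with respect to $\nu$ gives
\[
N2^{-k-1}\le\sum_{i<N}\sum_{j=2}^k2^{-j}p_{ij}\le C_0+C\eta N .
\]
Letting $N\to\infty$, we conclude that $\eta\gtrsim2^{-k}\gtrsim16^{-C_0}$.

Since $\beta^\tau_\Gamma\le\theta^\tau_\Gamma$, a coarse $\epsilon$-tangent field would satisfy \eqref{eq:weak} with $\eta=0$, which is impossible. By Chebyshev's inequality, \eqref{eq:main} implies \eqref{eq:weak} with both coefficients multiplied by $\epsilon^{-2}$. So the logarithm in \eqref{eq:main} cannot be improved. \qed

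\subsection{Proof of (ii)}
Suppose that $f$ is $1$-Lipschitz and $\alpha_f(AB)\ge\alpha>0$ for all $B\in\cF$. Work again with $\cF_k$, and put
\[
D_i(x,y)=b^i\inf_{a\text{ affine}}\ \sup_{|h|\le2b^{-i}}|f(x+h,y)-a(h)| .
\]
Each $f(\cdot,y)$ is differentiable almost everywhere, so $\int_{[0,1]^2}D_i\,dx\,d\nu\to0$. Choose $S_i\in\cS_i$ on which the mean of $D_i$ tends to $0$. Divide $S_i$ into $b$ equal rows. Every second row has relative measure $2/b$, and so contains a point where $D_i=o(1)$.

Rescale $S_i$ to the unit square, subtract constants, and pass to a locally uniform limit along a subsequence. We obtain a $1$-Lipschitz map $f_k$ that is affine on $[-1,1]\times\{y\}$ for a $(3/b)$-dense set of $y\in[0,1]$. It satisfies $\alpha_{f_k}(AB_Q)\ge\alpha$ for all $Q\in\cT_j([0,1]^2)$ with $2\le j\le k$.

A further limit as $k\to\infty$ gives a Lipschitz map $f_\infty$ with this lower bound for all $j\ge2$. On $[-1,1]\times[0,1]$ it has the form $g(y)+xa(y)$, with $g$ and $a$ Lipschitz. If $g$ is differentiable at $y_0\in(0,1)$, then $f_\infty$ is differentiable at $(0,y_0)$. This contradicts the lower bound for small squares containing that point. \qed

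\begin{thebibliography}{99}
\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, \emph{Structure of null sets in the plane and applications}, European Congress of Mathematics, Eur. Math. Soc., Z\"urich, 2005, 3--22.
\bibitem{AO} G. Alberti and M. Ottolini, \emph{On the structure of continua with finite length and Go\l ab's semicontinuity theorem}, Nonlinear Anal. 153 (2017), 35--55.
\bibitem{BM} M. Badger and S. McCurdy, \emph{Subsets of rectifiable curves in Banach spaces II: universal estimates for almost flat arcs}, Illinois J. Math. 67 (2023).
\bibitem{Bate} D. Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020), 1--65.
\bibitem{BC} H. H. Bauschke and P. L. Combettes, \emph{Convex analysis and monotone operator theory in Hilbert spaces}, 2nd ed., Springer, 2017.
\bibitem{CJ} M. Cs\"ornyei and P. Jones, \emph{Product formulas for measures and applications to analysis and geometry}, lecture, Stony Brook, 2011.
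\bibitem{DES} G. C. David, S. Eriksson-Bique and R. Schul, \emph{Coarse and pointwise tangent fields}, arXiv:2508.04653.
\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.
\bibitem{Dorronsoro} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.
\bibitem{Gaspar} A. G\'asp\'ar, \emph{Solution of Laczkovich's Lipschitz mapping problem}, arXiv:2610.38834.
\bibitem{GJ} N. Gozlan and N. Juillet, \emph{On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. 120 (2020), 434--463.
\bibitem{Jones} P. W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. 102 (1990), 1--15.
\bibitem{Okikiolu} K. Okikiolu, \emph{Characterization of subsets of rectifiable curves in $\R^n$}, J. London Math. Soc. 46 (1992), 336--348.
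\bibitem{Schul} R. Schul, \emph{Subsets of rectifiable curves in Hilbert space---the analyst's TSP}, J. Anal. Math. 103 (2007), 331--375.
\bibitem{Takac} J. Tak\'a\v c, \emph{Perturbations of measures and sets having curves in $d$ directions}, arXiv:2604.15887.
\end{thebibliography}

\end{document}
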